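\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\HH{\mathbb{H}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\re{\operatorname{Re}}
\newcommand\so{\mathfrak{so}}
\newcommand\AdS{\mathrm{AdS}}
\newcommand\II{\mathrm{II}}
\newcommand\calH{\mathcal{H}}
\newcommand\calE{\mathcal{E}}
\newcommand\calU{\mathcal{U}}
\newcommand\olX{\overline{X}}
\newcommand\bs{\backslash}
\newcommand\pr{\mathrm{par}}
\newcommand\ess{\mathrm{ess}}
\newcommand\Hd{\mathcal{H}_{\mathrm{d}}}
\newcommand\Gpar{\widehat{G}_{\mathrm{par}}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
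\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Discrete spectrum of Anosov quotients]
{Discrete spectrum of Anosov quotients:\\ a Lax--Phillips theorem in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an Anosov subgroup of a semisimple Lie group $G$ of any rank.
We prove that, away from the representations which arise by unitary induction
from proper parabolic subgroups, $L^2(\Gamma\bs G)$ decomposes discretely with
finite multiplicities. We then show that this discrete part can be nonzero for
a Zariski dense subgroup of infinite covolume in a simple group of higher rank.
This happens for every small deformation in $\SO_0(n,2)$, $n\geq 5$, of a
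torsion-free uniform lattice of $\SO_0(n,1)$. For these groups
$L^2(\Gamma\bs G)$ has non-tempered irreducible subrepresentations, and the
Hodge Laplacian has a positive eigenvalue, although the bottom of the scalar
spectrum is known not to be an eigenvalue in the Zariski dense case.
\end{abstract}

\maketitle

\section{Introduction}
The spectrum of a convex cocompact hyperbolic manifold of infinite volume has
two sources. The ends produce the same continuous spectrum as hyperbolic space,
while the compact core may carry bound states. By the work of Lax and Phillips
\cite{LP}, the spectrum below that of hyperbolic space consists of eigenvalues
of finite multiplicity. By that of Patterson and Sullivan \cite{Pat,Sul}, such
eigenvalues are present as soon as the critical exponent exceeds half of its
largest possible value. In the language of representation theory, the
non-tempered part of $L^2(\Gamma\bs G)$ is discrete, and it is often nonzero.
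Bunke and Olbrich \cite{BO} have carried this much further, to a Plancherel
theorem for convex cocompact groups in rank one. In this paper we consider the
two corresponding problems in higher rank. Which part of $L^2(\Gamma\bs G)$
must be discrete when $\Gamma$ is an Anosov subgroup? And can
$L^2(\Gamma\bs G)$ contain any non-tempered irreducible subrepresentation when
$G$ is simple of rank at least two and $\Gamma$ is Zariski dense but not a
lattice?

The published results on eigenfunctions in higher rank point toward a negative
answer to the second problem. Let $X=G/K$ be the symmetric space. Weich and
Wolf \cite{WW} exclude tempered joint eigenfunctions in $L^2(\Gamma\bs X)$ for
a class of groups which includes the Anosov subgroups of infinite covolume.
Edwards and Oh \cite{EO}, for Borel Anosov subgroups, and Edwards, Fr\k{a}czyk,
Lee and Oh \cite{EFLO}, in general, prove that the bottom of the spectrum of
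$\Gamma\bs X$ is not an eigenvalue when $\Gamma$ is a torsion-free Zariski
dense non-lattice in a simple group of higher rank. The latter paper asks
whether such a quotient can have any square integrable eigenfunction. Moreover,
$L^2(\Gamma\bs G)$ is tempered for all Borel Anosov subgroups of most higher
rank groups \cite{LWW}. The first Zariski dense non-lattices for which it is
not tempered were found by Fr\k{a}czyk and Oh \cite{FO}, by deforming lattices
of $\SO_0(n,1)$ inside $\SO_0(n,2)$. In view of \cite{EFLO}, these are examples
of non-temperedness without a ground state, cf.\ \cite[\S 8.6]{Oh}. Non-tempered
subrepresentations are known to occur for lattices in suitable proper algebraic
subgroups $H\subset G$, where they come from the discrete series of $H\bs G$
\cite{FJ,BLS}, but that construction is unavailable once $\Gamma$ is Zariski
dense.

We now state our results. Let $G$ be a connected noncompact semisimple Lie
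group with finite center, and $\widehat G$ its unitary dual. We denote by
$\Gpar\subset\widehat G$ the closed set of irreducible representations which
are weakly contained in the family
\[
\{\Ind_Q^G\tau:\ Q\neq G \text{ parabolic},\ \tau \text{ a unitary
representation of } Q\}.
\]
Here $\tau$ need not be trivial on the unipotent radical. Since
$L^2(G)=\Ind_Q^G L^2(Q)$, every tempered representation lies in $\Gpar$. In
rank one $Q$ is amenable, so $\Gpar$ is exactly the tempered dual.

\begin{thmA}
Let $\Gamma\subset G$ be Anosov with respect to some proper parabolic subgroup,
or more generally a coarse retract (Definition~\ref{def:retract}). Then there
is a $G$-invariant orthogonal decomposition
\[
L^2(\Gamma\bs G)=\Hd\oplus\calH_{\pr},
\]
where $\calH_{\pr}$ is supported on $\Gpar$, and $\Hd$ is a Hilbert sum of
irreducible representations which do not lie in $\Gpar$. Every point of
$\widehat G\setminus\Gpar$ has a neighbourhood containing only finitely many of
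these summands, counted with multiplicity.
\end{thmA}

\begin{rem}
In higher rank one cannot replace $\Gpar$ by the tempered dual. For the groups
of \cite{FO}, the bottom of the spectrum of $\Gamma\bs X$ lies below that of
$X$, cf.\ \cite{LWW}, and it is not an eigenvalue.
\end{rem}

Our second result answers the second problem in the affirmative.

\begin{thmB}
Let $G=\SO_0(n,2)$, $n\geq 5$, and let $\Gamma_0$ be a torsion-free uniform
lattice in $\SO_0(n,1)\subset G$. If $\sigma:\Gamma_0\to G$ is a homomorphism
sufficiently close to the inclusion and $\Gamma=\sigma(\Gamma_0)$, then:
\begin{enumerate}
\item $\Hd\neq0$, so that $L^2(\Gamma\bs G)$ contains a non-tempered
irreducible representation with finite positive multiplicity;
\item the Hodge Laplacian on the $L^2$ forms of degree $n$ on $\Gamma\bs X$ has
a positive eigenvalue.
\end{enumerate}
Furthermore, for every $\ell$ there is a Zariski dense Anosov subgroup of
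infinite covolume of this form for which $\Hd$ has at least $\ell$ irreducible
summands. Apart from \textup{(ii)}, the same holds for $n=3,4$ in a suitable
finite cover of $\SO_0(n,2)$.
\end{thmB}

Thus the groups of Fr\k{a}czyk and Oh, taken close enough to $\Gamma_0$, do
have bound states. These are sections of a line bundle over $\Gamma\bs X$. We
make no claim about the question of \cite{EFLO} in its original form, which
concerns scalar functions, and all of our examples have rank two.

Theorem~B follows from a criterion which is not perturbative,
Theorem~\ref{thm:hyp}. It suffices that $\Gamma$ act cocompactly on a spacelike
hypersurface of anti-de Sitter space whose second fundamental form is small in
mean square, the bound depending only on $n$. We also show that, for any Anosov
subgroup, the summands of $\Hd$ persist under deformation
(Corollary~\ref{cor:stable}). This may be compared with the stable discrete
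spectrum which Kassel and Kobayashi \cite{KK} construct by Poincar\'e series on
pseudo-Riemannian locally symmetric spaces. No Poincar\'e series of
eigenfunctions is summed here.

\bigskip

\noindent{\bf Overview of the proofs}

\noindent Theorem~A is an analogue of one half of the HVZ theorem for $N$-body
Hamiltonians, with the parabolic subgroups in the role of the cluster
decompositions. An observer far out in $\Gamma\bs X$ can look back toward the
core. If $\Gamma$ is Anosov, a theorem of Kapovich and Leeb \cite{KL} allows
one to choose the line of sight so that it hardly changes when the observer
moves a bounded distance. This gives a map from $\Gamma\bs G$ to the geodesic
compactification of $X$ which is asymptotically $G$-equivariant. Modulo compact
operators, $L^2(\Gamma\bs G)$ then carries a system of imprimitivity based on
the sphere at infinity, and the stabilizers of points on that sphere are
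parabolic. The use of crossed products to locate essential spectra is due to
Georgescu and Iftimovici \cite{GI}, and the passage from a boundary of this
kind to the Calkin algebra is also familiar from operator algebras, cf.\
\cite{Sk}.

For Theorem~B we use the fact that the symmetric space of $\SO_0(n,2)$ is
Hermitian, and consider the operator $\Box=\bar\partial^*\bar\partial$ on
automorphic forms of weight $k$. There are two model problems, one for each
class of maximal parabolic subgroups. The main estimate is that both have a
spectral gap when
\[
n/2<k<n-1.
\]
The proof of Theorem~A then shows that the spectrum of $\Box$ on $\Gamma\bs X$
is discrete near $0$, and it remains to find a test section of small energy.
For $\Gamma_0$ itself there is one of energy zero, namely the classical
generator of the holomorphic discrete series of the hyperboloid
$\SO_0(n,2)/\SO_0(n,1)$ \cite{FJ,OO}. It is built from the timelike vector
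fixed by $\Gamma_0$. In general we replace that vector by the unit normal of an
invariant hypersurface.

\bigskip

In \S 2 we construct the map to the compactification, and in \S 3 we prove
Theorem~A. The model problems are treated in \S 4 and the test sections in
\S 5, where Theorem~B is proved. The Appendix recalls the bending construction,
which supplies the Zariski dense deformations.

\section{Geometric preliminaries}

\subsection{The sphere at infinity}
We refer to \cite{Eb} for the following facts. Let $o\in X$ be the point fixed
by $K$, and let $\olX=X\sqcup\partial X$ be the geodesic compactification. It
is a compact metrizable space on which $G$ acts continuously. The stabilizer of
a point of $\partial X$ is a proper parabolic subgroup $Q$, and since $G=KQ$,
the orbits of $G$ and of $K$ in $\partial X$ coincide. If a sequence in $X$
converges to a point of $\partial X$, then any sequence at bounded distance
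from it has the same limit. By compactness, for every
$\varphi\in C(\olX)$ and $D>0$,
\begin{equation}\label{eq:slow}
\sup\{|\varphi(x)-\varphi(x')|:\ d(x,x')\leq D\}\longrightarrow 0
\qquad\text{as } d(o,x)\to\infty,
\end{equation}
and this is uniform for $\varphi$ in a compact subset of $C(\olX)$.

\subsection{Coarse retracts}
Theorem~A uses only one property of Anosov subgroups. It is a version of the
notion of coarse equivariant retract from \cite{KL}.

\begin{Def}\label{def:retract}
A discrete subgroup $\Gamma\subset G$ is a \emph{coarse retract} if there is a
Borel map $r:G\to X$ such that
\begin{enumerate}
\item $r(\gamma g)=\gamma r(g)$ for $\gamma\in\Gamma$, $g\in G$;
\item $r(G)$ lies within bounded distance of $\Gamma o$;
\item $\sup\{d(r(gh),r(g)):\ g\in G,\ h\in B\}<\infty$ for each compact
$B\subset G$.
\end{enumerate}
\end{Def}

\begin{lemma}[Kapovich--Leeb]
Anosov subgroups are coarse retracts.
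\end{lemma}

\begin{proof}
We recall how this follows from the main theorem of \cite{KL}. That theorem
provides a $\Gamma$-invariant open subset $X\sqcup\Omega$ of the maximal Satake
compactification, on which $\Gamma$ acts properly discontinuously and
cocompactly, and such that $\Omega$ is a union of boundary components. Choose a
compact $C\subset X\sqcup\Omega$ whose translates cover $X\sqcup\Omega$.

The Satake compactification is the closure of $X$ in a projectivized cone of
positive semidefinite matrices, and two limit points lie in the same boundary
component when they have the same range. Points at bounded distance in $X$ are
represented by comparable matrices. Hence two sequences at bounded distance
which converge to the boundary have limits in the same component. It follows
that the closure $C_D$ of the $D$-neighbourhood of $C\cap X$ is a compact
subset of $X\sqcup\Omega$, so that $\gamma C$ meets $C_D$ for only finitely
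many $\gamma$. Now take a Borel fundamental domain
$\mathcal F\subset\{g:\ go\in C\}$ for $\Gamma$ in $G$, and put
$r(\gamma g)=\gamma o$ for $g\in\mathcal F$. Properties (i) and (ii) are clear,
and the finiteness just proved gives (iii).
\end{proof}

For a coarse retract we define
\[
\zeta:\Gamma\bs G\longrightarrow X,\qquad \zeta(\Gamma g)=g^{-1}r(g).
\]
This is a well-defined Borel map by (i). Since
$d(o,\zeta(\Gamma g))=d(go,r(g))$, property (ii) shows that
\begin{equation}\label{eq:proper}
d(o,\zeta(y))\to\infty\qquad\text{as } y\to\infty \text{ in }\Gamma\bs G.
\end{equation}
Property (iii) says precisely that, for compact $B\subset G$,
\begin{equation}\label{eq:equiv}
\sup\{d(\zeta(yh),h^{-1}\zeta(y)):\ y\in\Gamma\bs G,\ h\in B\}<\infty.
\end{equation}

\section{The boundary algebra and the essential spectrum}
Let $R$ be the representation of $G$ on $L^2(\Gamma\bs G)$ by right
translation. We extend unitary representations to the full group
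$C^*$-algebra $C^*(G)$, and set
\[
\|f\|_{\pr}=\sup_{Q,\tau}\|(\Ind_Q^G\tau)(f)\|,\qquad f\in C^*(G),
\]
with $Q$ and $\tau$ as in the introduction. We write $\|T\|_{\ess}$ for the
distance from an operator $T$ to the compact operators. The facts about crossed
products used below, including Mackey's imprimitivity theorem, may be found in
\cite{Wil}.

\subsection{The essential norm}

\begin{prop}\label{prop:ess}
If $\Gamma$ is a coarse retract, then $\|R(f)\|_{\ess}\leq\|f\|_{\pr}$ for all
$f\in C^*(G)$.
\end{prop}

\begin{proof}
Let $m(y,g)$ be a bounded Borel function on $(\Gamma\bs G)\times G$ which
vanishes for $g$ outside a compact set, and consider the operator
\begin{equation}\label{eq:Tm}
u\longmapsto\int_G m(y,g)\,u(yg)\,dg.
\end{equation}
Its norm is at most $\int\sup_y|m(y,g)|\,dg$. If $m$ also has compact support
in $y$, then its Schwartz kernel on $(\Gamma\bs G)^2$ is bounded and compactly
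supported, so it is Hilbert--Schmidt. Therefore \eqref{eq:Tm} is compact
whenever $\sup_g|m(y,g)|\to0$ as $y\to\infty$.

The full crossed product $C(\olX)\rtimes G$ is the $C^*$-completion of
$C_c(\olX\times G)$, with the operations
\[
(F*F')(x,g)=\int_G F(x,h)F'(h^{-1}x,h^{-1}g)\,dh,\qquad
F^*(x,g)=\overline{F(g^{-1}x,g^{-1})}.
\]
Let $T_F$ be the operator \eqref{eq:Tm} with $m(y,g)=F(\zeta(y),g)$. Then
$T_FT_{F'}$ and $T_F^*$ are again of the form \eqref{eq:Tm}, with $m$ equal to
\[
\int_G F(\zeta(y),h)F'(\zeta(yh),h^{-1}g)\,dh
\qquad\text{and}\qquad\overline{F(\zeta(yg),g^{-1})},
\]
respectively. By \eqref{eq:slow}, \eqref{eq:proper} and \eqref{eq:equiv},
replacing $\zeta(yh)$ by $h^{-1}\zeta(y)$ and $\zeta(yg)$ by $g^{-1}\zeta(y)$
changes these functions by errors which tend to $0$ as $y\to\infty$, uniformly
in $g$. So $T_FT_{F'}-T_{F*F'}$ and $T_F^*-T_{F^*}$ are compact.

Thus $F\mapsto T_F$ induces a $*$-homomorphism into the Calkin algebra. It is
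contractive for the norm of $L^1(G;C(\olX))$, and hence extends to
$C(\olX)\rtimes G$. If $F\in C_c(X\times G)$, then $T_F$ is compact by
\eqref{eq:proper}. The homomorphism therefore vanishes on the ideal
$C_0(X)\rtimes G$, and factors through the quotient, which is
$C(\partial X)\rtimes G$ \cite[Proposition 3.19]{Wil}.

Now let $f\in C_c(G)$ and take $F(x,g)=f(g)$, so that $T_F=R(f)$. The norm in a
$C^*$-algebra is computed by its irreducible representations, so
\[
\|R(f)\|_{\ess}\leq\sup\|U(f)\|,
\]
where the supremum is over the irreducible covariant pairs $(E,U)$, consisting
of a projection-valued measure $E$ on $\partial X$ and a unitary representation
$U$ of $G$. Fix such a pair. The $K$-invariant continuous functions on
$\partial X$ are $G$-invariant, so by Schur's lemma they act by scalars, that
is, by evaluation on some orbit $\mathcal O\cong G/Q$. Applying this to such a
function whose zero set is $\mathcal O$, we see that $E$ is concentrated on
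$\mathcal O$. By the imprimitivity theorem, $U\cong\Ind_Q^G\tau$ for some
unitary representation $\tau$ of $Q$. This proves the inequality on $C_c(G)$,
which is dense in $C^*(G)$.
\end{proof}

\subsection{The discrete part}

\begin{proof}[Proof of Theorem~A]
Let $I=\{f\in C^*(G):\|f\|_{\pr}=0\}$. This is a closed ideal, the norm of
$C^*(G)/I$ is $\|\cdot\|_{\pr}$, and $\Gpar=\{\pi:\pi(I)=0\}$. Let $\Hd$ be the
closed span of $R(I)L^2(\Gamma\bs G)$, and $\calH_{\pr}$ its orthogonal
complement. Both are $G$-invariant, and $I$ annihilates $\calH_{\pr}$. Thus
$\calH_{\pr}$ is supported on $\Gpar$, and
\begin{equation}\label{eq:Hpar}
\|R(f)|_{\calH_{\pr}}\|\leq\|f\|_{\pr},\qquad f\in C^*(G).
\end{equation}

By Proposition~\ref{prop:ess}, $R(I)$ is a $C^*$-algebra of compact operators.
It acts nondegenerately on $\Hd$, so $\Hd$ is a Hilbert sum of irreducible
$I$-modules \cite[\S 1.4]{Arv}. Since $I$ is an ideal, each of these is
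invariant and irreducible under $G$, and none lies in $\Gpar$. Finally, if
$\pi\notin\Gpar$, choose $f\in I$ with $\|\pi(f)\|>1$. The set
$\{\pi':\|\pi'(f)\|>1\}$ is an open neighbourhood of $\pi$, and it contains
only finitely many summands because $R(f)$ is compact.
\end{proof}

Combining this with the semicontinuity of the spectrum under deformation, which
goes back to Fell \cite{Fell} and is used in a similar way in \cite{FO}, we
obtain the following. It is not needed for Theorem~B.

\begin{cor}\label{cor:stable}
Let $\Gamma$ be Anosov, let $\pi$ be a summand of $\Hd$, and let $\calU$ be an
open neighbourhood of $\pi$ in $\widehat G\setminus\Gpar$. If
$\sigma:\Gamma\to G$ is sufficiently close to the inclusion, then
$L^2(\sigma(\Gamma)\bs G)$ has an irreducible subrepresentation in $\calU$.
\end{cor}

\begin{proof}
The homomorphisms near the inclusion are Anosov, and they are quasi-isometric
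embeddings with uniform constants \cite[\S 5]{GW}. So for compact $B\subset G$,
the sets $\sigma^{-1}(B)$ lie in a fixed finite subset of $\Gamma$; in
particular we may assume that $\sigma$ is injective. For $\psi\in C_c(G)$ put
$\psi_\sigma(g)=\sum_\gamma\psi(\sigma(\gamma)g)$. Then
\[
\|\psi_\sigma\|^2_{L^2(\sigma(\Gamma)\bs G)}
=\sum_{\gamma\in\Gamma}\int_G\psi(\sigma(\gamma)g)\overline{\psi(g)}\,dg
\]
is a finite sum, and is continuous in $\sigma$. The map
$\psi\mapsto\psi_\sigma$ has dense range and commutes with right translation.
Hence, if $R_\sigma$ denotes the representation on $L^2(\sigma(\Gamma)\bs G)$,
then $\|R_\sigma(f)\|$ is lower semicontinuous in $\sigma$ for $f\in C_c(G)$,
and so for all $f\in C^*(G)$.

Choose $f$ with $\pi(f)\neq0$ which is annihilated by every irreducible
representation outside $\calU$. Then $f\in I$, and $R_\sigma(f)\neq0$ for
$\sigma$ near the inclusion. By Theorem~A for $\sigma(\Gamma)$, $f$ acts
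nontrivially on some irreducible summand, which must then lie in $\calU$.
\end{proof}

\section{Parabolic models}
We now specialize to $\SO_0(n,2)$, $n\geq3$, and find an operator which is
uniformly positive in all the induced representations.

\subsection{The operator $\Box$}
Let $e_1,\dots,e_n,f_1,f_2$ be an orthogonal basis of $\RR^{n,2}$ with
$\la e_j,e_j\ra=1$ and $\la f_i,f_i\ra=-1$. We identify $\so(n,2)$ with
$\Lambda^2\RR^{n,2}$ by
\[
(a\wedge b)x=\la b,x\ra a-\la a,x\ra b,\qquad\text{so that}\quad
[Y,a\wedge b]=Ya\wedge b+a\wedge Yb,
\]
and set
\[
A_j=f_1\wedge e_j,\qquad B_j=f_2\wedge e_j,\qquad J=f_1\wedge f_2,\qquad
Z_j=A_j+iB_j.
\]
Thus $A_j$ interchanges $f_1$ and $e_j$, $B_j$ interchanges $f_2$ and $e_j$,
and
\[
Jf_1=f_2,\qquad Jf_2=-f_1,\qquad [A_j,B_j]=-J,\qquad [J,Z_j]=-iZ_j.
\]
The Lie algebra of $K$ is $\so(n)\oplus\RR J$. We give $X$ the metric in which
the $A_j$ and $B_j$ are orthonormal.

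Fix a rational number $k$ with $n/2<k<n-1$, and write
\[
s=k-n/2>0,\qquad d=n-1-k>0.
\]
If $k$ is an integer, which can be arranged when $n\geq5$, let $G=\SO_0(n,2)$.
In general, if $k$ has denominator $m$, let $G$ be the $m$-fold cover of
$\SO_0(n,2)$ for which $K=\SO(n)\times(\RR/2\pi m\ZZ)$. Let $\chi_k$ be the
character of $K$ which is trivial on $\SO(n)$ and has
$\chi_k(\exp tJ)=e^{ikt}$. In a unitary representation $(U,\calH)$ of $G$, the
vectors which transform by $\chi_k$ are said to have \emph{weight} $k$. They
form a subspace $\calH^k$, with orthogonal projection $P_k$.

For a smooth vector $u\in\calH^k$, the identity
$Z_j^*Z_j=-A_j^2-B_j^2+iJ$ gives
\[
\calE(u):=\sum_{j=1}^n\|Z_ju\|^2=\la\Box u,u\ra,\qquad
\Box=-\sum_{j=1}^n(A_j^2+B_j^2)-nk.
\]
On $\calH^k$, the operator $\Box+nk+k^2$ agrees with the Nelson Laplacian
\[
\mathcal L=-\sum_j(A_j^2+B_j^2)-J^2-\sum_{i<j}(e_i\wedge e_j)^2,
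\]
which commutes with $K$. By \cite{NS,Nel}, $\mathcal L$ is essentially
self-adjoint on smooth vectors, and $e^{-\mathcal L}$ is obtained by
integrating $U$ against the heat kernel of $G$, which lies in $L^1(G)$. Hence
$\Box$ is essentially self-adjoint on the smooth vectors of $\calH^k$, and
there is a single function $\beta_k\in L^1(G)$ such that
\begin{equation}\label{eq:heat}
U(\beta_k)=e^{-\Box}P_k\qquad\text{for every unitary representation }U.
\end{equation}

The rest of this section is devoted to the proof of the following estimate.

\begin{prop}\label{prop:gap}
There is a constant $c=c(n,k)>0$ such that $\Box\geq c$ on the vectors of
weight $k$ in $\Ind_Q^G\tau$, for every proper parabolic subgroup $Q$ and every
unitary representation $\tau$ of $Q$. Equivalently,
$\|\beta_k\|_{\pr}\leq e^{-c}$.
\end{prop}

By induction in stages we may assume that $Q$ is maximal, hence the stabilizer
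of a null plane or of a null line. Let $\mathfrak q$ be its Lie algebra and
$\mathfrak n$ the Lie algebra of its unipotent radical. The induced
representation acts by right translation on functions $\phi$ on $G$, with
values in the space of $\tau$, such that
\[
\phi(qg)=|\det\Ad(q)|_{\mathfrak n}|^{1/2}\,\tau(q)\phi(g),\qquad
\|\phi\|^2=\int_K\|\phi(\kappa)\|^2\,d\kappa.
\]
Its smooth vectors are smooth functions \cite{Pou}.

Let $\phi$ be a smooth unit vector of weight $k$. Then $v=\phi(e)$ is a smooth
unit vector for $\tau$. Since $\Ad(K)$ acts on the $Z_j$ by unitary matrices,
$\sum_j\|(Z_j\phi)(\kappa)\|^2$ does not depend on $\kappa\in K$, and so
\begin{equation}\label{eq:energy}
\calE(\phi)=\sum_j\|(Z_j\phi)(e)\|^2.
\end{equation}
These terms are computed by the following rule. If $Z\equiv Y+aJ$ modulo
$\so(n)_{\CC}$, with $Y\in\mathfrak q_{\CC}$ and $a\in\CC$, then
\begin{equation}\label{eq:rule}
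(Z\phi)(e)=\bigl(Y+\varrho(Y)+iak\bigr)v,\qquad
\varrho(Y)=\tfrac12\operatorname{tr}(\operatorname{ad}Y|_{\mathfrak n}).
\end{equation}
On the right, elements of $\mathfrak q$ act through $\tau$, and thus as
skew-symmetric operators.

\subsection{The stabilizer of a null plane}
Take the plane spanned by $l_1=f_1+e_1$ and $l_2=f_2+e_2$. Then $\mathfrak n$
is the Heisenberg algebra with basis
\[
N_j'=l_1\wedge e_j,\quad N_j''=l_2\wedge e_j\quad(3\leq j\leq n),\qquad
N=l_1\wedge l_2,
\]
and $[N_j',N_j'']=-N$. The element $H=A_1+B_2\in\mathfrak q$ acts as the
identity on the plane, so $\varrho(H)=n-1$. Put $\lambda=\la iNv,v\ra\in\RR$.

For $j\geq3$ we have $Z_j\equiv N_j'+iN_j''$, and
\[
\|(N_j'+iN_j'')v\|^2=\|(N_j'-iN_j'')v\|^2+2\lambda.
\]
Hence $\|(Z_j\phi)(e)\|^2\geq2\max(\lambda,0)$. Next, $N\equiv J+A_2-B_1$, so
$Z_1-iZ_2\equiv H-iN+iJ$, and \eqref{eq:rule} gives
\[
((Z_1-iZ_2)\phi)(e)=(H-iN+d)v.
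\]
The inner product of this vector with $v$ has real part $d-\lambda$. Since
$0<d<2(n-2)$, we conclude from \eqref{eq:energy} that
\[
\calE(\phi)\geq\tfrac12(d-\lambda)^2+2(n-2)\max(\lambda,0)\geq\tfrac12d^2.
\]

\subsection{The stabilizer of a null line}
This case is more delicate. Take the line spanned by $l=f_2+e_n$. Now
$\mathfrak n$ is abelian, with basis
\[
N_0=l\wedge f_1=-J-A_n,\qquad N_j=l\wedge e_j\equiv B_j\quad(1\leq j<n).
\]
We also use the elements $Y_0=B_n$ and $Y_j=A_j$, $1\leq j<n$, of
$\mathfrak q$. They satisfy $\varrho(Y_0)=n/2$, $\varrho(Y_j)=0$, and
\begin{equation}\label{eq:comm}
\operatorname{ad}Y_0|_{\mathfrak n}=\operatorname{Id},\qquad
[Y_j,N_0]=N_j,\qquad [Y_j,N_i]=\delta_{ij}N_0\qquad(i,j\geq1).
\end{equation}

The operators $\xi_j=iN_j$ are commuting and self-adjoint. We use the same
letters for the coordinates $\xi=(\xi_0,\xi')$ on their joint spectrum in
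$\RR\times\RR^{n-1}$, and we let $\mu$ be the spectral measure of $v$, which is
a probability measure. Since $Z_n=iY_0-N_0-J$ and $Z_j\equiv Y_j+iN_j$ for
$j<n$, formulas \eqref{eq:energy} and \eqref{eq:rule} become
\begin{equation}\label{eq:line}
\calE(\phi)=\sum_{j=0}^{n-1}\|(Y_j+a_j(\xi))v\|^2,\qquad
a(\xi)=(\xi_0-s,\ \xi').
\end{equation}

By \eqref{eq:comm}, conjugation by $\tau(\exp tY_j)$ acts on functions of $\xi$
through the linear flow $\Phi^j_t$ of the vector field $D_j$, where
\[
D_0=\xi_0\partial_{\xi_0}+\xi'\cdot\partial_{\xi'},\qquad
D_j=\xi_j\partial_{\xi_0}+\xi_0\partial_{\xi_j}\quad(j\geq1).
\]
We claim that
\begin{equation}\label{eq:parts}
2\re\la Y_jv,\psi(\xi)v\ra=-\int D_j\psi\,d\mu
\end{equation}
if the real function $\psi$ is either affine, or else homogeneous of degree $0$
and $C^1$ on $\RR^n\setminus\{0\}$. In the second case we set
$\psi(0)=D_j\psi(0)=0$, which is consistent since the flows fix the origin. For
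affine $\psi$, \eqref{eq:parts} is just \eqref{eq:comm}. In the second case
$\psi$ and $D_j\psi$ are bounded, so we may differentiate the identity
\[
\la\psi(\xi)\,\tau(e^{-tY_j})v,\ \tau(e^{-tY_j})v\ra
=\int\psi(\Phi^j_t\xi)\,d\mu(\xi)
\]
at $t=0$. Consequently, if $b=(b_0,\dots,b_{n-1})$ has components of either
type, then
\begin{equation}\label{eq:mult}
2\re\sum_j\la(Y_j+a_j)v,\,b_jv\ra=\int L[b]\,d\mu,\qquad
L[b]=\sum_j(2a_jb_j-D_jb_j).
\end{equation}

We apply this with two multipliers. The first is $b=a$, for which
$L[a]=2|a|^2-n\xi_0$. The left side of \eqref{eq:mult} is then at most
$\calE(\phi)+\int|a|^2\,d\mu$, so
\begin{equation}\label{eq:first}
\int V\,d\mu\leq\calE(\phi),\qquad V(\xi)=(\xi_0-s)^2+|\xi'|^2-n\xi_0.
\end{equation}
The function $V$ tends to infinity with $|\xi|$, and $V\geq s^2$ where
$\xi_0\leq0$. Hence $\{V\leq s^2/2\}$ is a compact subset of the open
half-space $\xi_0>0$.

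The second multiplier deals with this half-space. Put $b=0$ for $\xi_0\leq0$,
and for $\xi_0>0$ put
\[
W=\frac{|\xi'|^2}{\xi_0^2},\qquad \theta=(1+W)^{1-n},\qquad
b_0=\theta W,\qquad b_j=-\theta\,\frac{\xi_j}{\xi_0}\quad(j\geq1).
\]
These functions are homogeneous of degree $0$. Away from the origin they vanish
to order at least $2n-4\geq2$ at $\xi_0=0$, so they are $C^1$ there. Moreover
$|b|^2=W(1+W)^{3-2n}\leq1$, and so by \eqref{eq:line} and \eqref{eq:mult},
\begin{equation}\label{eq:second}
\int L[b]\,d\mu\leq2\,\calE(\phi)^{1/2}.
\end{equation}
To compute $L[b]$ for $\xi_0>0$, observe that $D_0b_0=0$ and
$\sum_ja_jb_j=-s\theta W$, while
\[
\sum_{j\geq1}D_j\Bigl(\frac{\xi_j}{\xi_0}\Bigr)=n-1-W,\qquad
\sum_{j\geq1}\frac{\xi_j}{\xi_0}\,D_jW=2W(1-W).
\]
Using $2s+1=n-1-2d$, we obtain
\begin{align*}
L[b]&=\theta\left(n-1-(2s+1)W-\frac{2(n-1)W(1-W)}{1+W}\right)\\
&=\theta\left(2dW+(n-1)\frac{(1-W)^2}{1+W}\right).
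\end{align*}
Since $d>0$, this is continuous and strictly positive for $\xi_0>0$. Elsewhere
$L[b]$ vanishes.

It follows that there is a constant $C=C(n,k)$ with $V+C\,L[b]\geq s^2/2$ on
all of $\RR^n$. Integrating this against $\mu$, and using \eqref{eq:first} and
\eqref{eq:second}, we arrive at
\[
\calE(\phi)+2C\,\calE(\phi)^{1/2}\geq s^2/2.
\]
This bounds $\calE(\phi)$ below by a positive constant which depends only on
$n$ and $k$, and the proof of Proposition~\ref{prop:gap} is complete. \qed

\medskip

We record what this means for the quotient.

\begin{cor}\label{cor:below}
Let $\Gamma\subset G$ be a coarse retract. Then the spectrum of $\Box$ on
$L^2(\Gamma\bs G)^k$ in $[0,c)$ consists of isolated eigenvalues of finite
multiplicity. If there are at least $\ell$ of them, counted with multiplicity,
then $\Hd$ has at least $\ell$ irreducible summands.
\end{cor}

\begin{proof}
By \eqref{eq:heat} and Propositions \ref{prop:ess} and \ref{prop:gap}, we have
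$\|e^{-\Box}P_k\|_{\ess}\leq e^{-c}$, which is the first assertion. By
\eqref{eq:Hpar}, $\Box\geq c$ on $\calH_{\pr}^k$, so the eigenvectors in
question lie in $\Hd$. Finally, the multiplicity of a $K$-type in an
irreducible unitary representation is at most its dimension, so each summand
contributes at most one of them.
\end{proof}

\section{Spacelike hypersurfaces and bound states}
We keep the notation of \S 4.1, and let
$\AdS=\{p\in\RR^{n,2}:\la p,p\ra=-1\}$. Suppose that $M$ is a closed connected
$n$-manifold, that $\sigma:\pi_1(M)\to\SO_0(n,2)$ is a homomorphism, and that
\[
\iota:\widetilde M\longrightarrow\AdS
\]
is a $\sigma$-equivariant spacelike immersion. We give $M$ the induced
Riemannian metric, and write $\Delta_M\geq0$ for its Laplacian, $\II$ for the
second fundamental form, $\Sigma=\iota(\widetilde M)$ and
$\Gamma=\sigma(\pi_1(M))$.

\subsection{The fibration of $X$}
We identify $X$ with the space of negative definite planes in $\RR^{n,2}$, or
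equivalently of timelike geodesics in $\AdS$. Each of these meets $\Sigma$
exactly once, cf.\ \cite[\S 4.5]{Bar}. Indeed, for $x\in X$, the orthogonal
projection onto the Euclidean space $x^\perp$ does not decrease the length of
spacelike vectors. Its composition with $\iota$ is thus a local diffeomorphism
which pulls back the Euclidean metric to a complete one. So it is a covering
map, and hence a diffeomorphism.

It follows that $\iota$ is a proper embedding, that $\sigma$ is injective and
$\Gamma$ is discrete, and that $x$ contains a unique point $p(x)$ of $\Sigma$.
The map $p:X\to\Sigma$ is equivariant, and it is smooth by the implicit
function theorem. In particular $\Gamma$ acts freely on $X$.

Call a pair of vectors \emph{positive} if it lies in the $G$-orbit of
$(f_1,f_2)$. Let $\nu(p)$ be the unit normal of $\Sigma$ for which $(p,\nu)$ is
positive. Each $x\in X$ has a unique positive basis $(p,w)$ with $p=p(x)$, and
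\[
w=\cosh t\ \nu(p)+\sinh t\ \omega,\qquad t\geq0,\quad
\omega\in T_p\Sigma,\quad|\omega|=1.
\]
Thus the fibre of $X$ over $p$ is a hyperbolic space $\HH^n$, with polar
coordinates $(t,\omega)$.

If $\perp$ denotes the component in $x^\perp$, then the squared length of a
tangent vector $(\dot p,\dot w)$ to $X$ is
\[
|\dot p^\perp|^2+|\dot w^\perp|^2
=|\dot p|^2+\sinh^2t\,\la\dot p,\omega\ra^2+|\dot w^\perp|^2,
\]
where $\dot p\in T_p\Sigma$ and $\dot w^\perp\in x^\perp$ are arbitrary. We
read off that
\begin{equation}\label{eq:vol}
\|dp\|\leq1,\qquad dV_X=\cosh t\ dV_{\HH^n}\,dV_\Sigma.
\end{equation}
In particular, $\Gamma$ has infinite covolume.

Extend $\la\cdot,\cdot\ra$ complex bilinearly and define, for $g\in G$,
\[
h(g)=\la g(f_1+if_2),\ \nu(p(go))\ra.
\]
This function has weight $-1$, it is invariant on the left under the preimage
of $\Gamma$ in $G$, and $|h|=\cosh t$.

When $m>1$ we use $h$ to lift $\Gamma$ to $G$. On $K$, which is a deformation
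retract of $G$, the function $h$ is a constant multiple of $(\chi_{-1/m})^m$.
So it has a smooth $m$-th root on $G$, of weight $-1/m$. The deck group of
$G\to\SO_0(n,2)$ permutes the $m$ roots simply transitively. Hence each element
of $\Gamma$ has a unique lift which fixes them, and these lifts form a subgroup
which we again call $\Gamma$. In all cases, then, $h^{-k}$ is a smooth function
of weight $k$ on $\Gamma\bs G$.

The group $\Gamma$ is a coarse retract. To see this, let $r(g)$ be the plane
spanned by $p(go)$ and $\nu(p(go))$. This map is equivariant, its image is
compact modulo $\Gamma$, and it is Lipschitz as a function of $go$ by
\eqref{eq:vol} and the compactness of $M$.

\subsection{Test sections}

\begin{thm}\label{thm:hyp}
Let $c=c(n,k)$ be as in Proposition~\ref{prop:gap}. Suppose that the
Schr\"odinger operator
\[
\Delta_M+\frac{k^2}{n}\,|\II|^2
\]
has at least $\ell$ eigenvalues less than $c/2$. Then $\Box$ has at least
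$\ell$ eigenvalues in $[0,c)$ on $L^2(\Gamma\bs G)^k$, and $\Hd$ has at least
$\ell$ irreducible summands. In particular, $\Hd\neq0$ provided
\[
\frac{1}{\operatorname{Vol}(M)}\int_M|\II|^2<\frac{nc}{2k^2}.
\]
\end{thm}

\begin{proof}
For $\psi\in C^\infty(M)$, consider $u(g)=\psi(p(go))\,h(g)^{-k}$. By
\eqref{eq:vol},
\[
\|u\|^2=\alpha\int_M|\psi|^2,\qquad
\alpha=\operatorname{Vol}(S^{n-1})\int_0^\infty
(\cosh t)^{1-2k}(\sinh t)^{n-1}\,dt,
\]
and $\alpha$ is finite because $k>n/2$.

The function $\sum_j|Z_ju|^2$ is right $K$-invariant, so it suffices to
estimate it at those $g$ for which $(gf_1,gf_2)=(p,w)$. At such a point $B_j$
is tangent to the fibre of $p$, since $B_jf_1=0$. Hence $Z_j$ acts on functions
of $p$ as the tangent vector $dp(A_j)$. Let $S=d\nu$ be the shape operator, a
symmetric endomorphism of $T\Sigma$. Since $Z_j(f_1+if_2)=0$, we have
\[
Z_jh=\la p+iw,\ S\,dp(A_j)\ra=i\sinh t\ \la S\omega,\,dp(A_j)\ra.
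\]
The $A_j$ are orthonormal and $\|dp\|\leq1$, so
\[
\sum_j|Z_jh|^2\leq|h|^2|S\omega|^2,\qquad
\sum_j|Z_j(\psi\circ p)|^2\leq|d\psi|^2.
\]
Therefore
\[
\sum_j|Z_ju|^2\leq2(\cosh t)^{-2k}\bigl(|d\psi|^2+k^2|S\omega|^2|\psi|^2\bigr).
\]
The mean of $|S\omega|^2$ over the unit sphere is $|\II|^2/n$, and integration
gives
\[
\sum_j\|Z_ju\|^2\leq2\alpha\int_M
\Bigl(|d\psi|^2+\frac{k^2}{n}|\II|^2|\psi|^2\Bigr).
\]

Since $\Gamma\bs X$ is complete, it has an exhaustion by smooth compactly
supported cutoffs whose gradients tend uniformly to zero. Multiplying $u$ by
these shows that $u$ lies in the form domain of $\Box$, with energy
$\sum_j\|Z_ju\|^2$. Now let $\psi$ range over the span of the first $\ell$
eigenfunctions of the Schr\"odinger operator. We obtain an $\ell$-dimensional
space on which the Rayleigh quotient of $\Box$ is less than $c$, and the
conclusion follows from the min-max principle and Corollary~\ref{cor:below}.
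For the last assertion, test the Schr\"odinger operator on the constant
function.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Take $k=n-2$ if $n\geq5$, and take $k=5/2$ if $n=4$ and $k=5/3$ if $n=3$.
Realize $\SO_0(n,1)$ as the stabilizer of $f_2$, and let
$\Sigma_0\cong\HH^n$ be the component of $\AdS\cap f_2^\perp$ through $f_1$.
This is a totally geodesic spacelike hypersurface. Put
$M=\Gamma_0\bs\Sigma_0$.

Choose $\eta\in C_c^\infty(\Sigma_0)$ with
$\sum_{\gamma\in\Gamma_0}\eta(\gamma^{-1}z)=1$, and for a homomorphism
$\sigma:\Gamma_0\to\SO_0(n,2)$ define
\[
\Psi_\sigma(z)=\sum_{\gamma\in\Gamma_0}\eta(\gamma^{-1}z)\,
\sigma(\gamma)\gamma^{-1}z\in\RR^{n,2},\qquad z\in\Sigma_0.
\]
This map is $\sigma$-equivariant. As $\sigma$ tends to the inclusion, it tends
to $z\mapsto z$ with all derivatives, uniformly on compact sets. So for
$\sigma$ near the inclusion,
\[
\iota_\sigma=\Psi_\sigma/\sqrt{-\la\Psi_\sigma,\Psi_\sigma\ra}
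\]
is a spacelike immersion into $\AdS$ near a compact fundamental domain, and
hence everywhere. The induced metrics on $M$ converge to the hyperbolic metric,
and $\II\to0$ uniformly. Thus, if the hyperbolic Laplacian of $M$ has $\ell$
eigenvalues less than $c/2$, then Theorem~\ref{thm:hyp} applies with this
$\ell$ for all $\sigma$ close to the inclusion. This is always the case for
$\ell=1$. Since $\Gpar$ contains the tempered dual, (i) follows.

For (ii), let $\mathfrak p$ be the span of the $A_j$ and $B_j$. The element
\[
\sum_{j=1}^n\bar Z_1\wedge\dots\wedge\bar Z_{j-1}\wedge Z_j\wedge
\bar Z_{j+1}\wedge\dots\wedge\bar Z_n\in\Lambda^n\mathfrak p_{\CC}
\]
is nonzero and $\SO(n)$-invariant, and has weight $n-2=k$. The dual space
therefore contains a vector of weight $-k$. Tensoring with it embeds
$L^2(\Gamma\bs G)^k$ into
$(L^2(\Gamma\bs G)\otimes\Lambda^n\mathfrak p_{\CC}^*)^K$, which is the space
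of $L^2$ forms of degree $n$. By Kuga's lemma \cite[Chapter II]{BW}, the Hodge
Laplacian acts there as minus the Casimir operator. On vectors of weight $k$
this is
\[
-\sum_j(A_j^2+B_j^2)+J^2=\Box+k(n-k)=\Box+2(n-2).
\]
So the Hodge Laplacian has an eigenvalue in $[2(n-2),\,2(n-2)+c)$.

Finally, by the Appendix we may choose $M$ with arbitrarily many eigenvalues
less than $c/2$, and so that there are homomorphisms with Zariski dense image
arbitrarily close to the inclusion. These are Anosov, because the inclusion is
Anosov with respect to the stabilizer of a null line and this condition is open
\cite{GW}. Their covolume is infinite by \eqref{eq:vol}.
\end{proof}

\appendix

\section{Zariski dense deformations}
We recall here the bending construction of Johnson and Millson \cite{JM}, in
the form used in \cite{Kas} and \cite{FO}.

By a theorem of Millson \cite{Mil}, in each dimension $n\geq3$ there is a
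closed hyperbolic manifold containing a connected, two-sided, nonseparating,
embedded totally geodesic hypersurface. Its cyclic covers dual to the
hypersurface have the same property. For fixed $\ell$, the $\ell$-th eigenvalue
of the cover of degree $a$ is $O(a^{-2})$, as one sees from $\ell$ slowly
varying test functions with disjoint supports. Let $M=\Gamma_0\bs\Sigma_0$ be
such a cover.

We may assume that the hypersurface lifts to $\Sigma_0\cap e_n^\perp$. Its
fundamental group $\Lambda$ is then a lattice in $\SO_0(n-1,1)$, which fixes
$e_n$ and $f_2$ and so commutes with $B_n$. The group $\Gamma_0$ is an HNN
extension of the fundamental group $\Gamma_1$ of the complement, with a stable
letter $\gamma$ which conjugates $\Lambda\subset\Gamma_1$ to another subgroup
of $\Gamma_1$. Hence
\[
\sigma_t|_{\Gamma_1}=\operatorname{id},\qquad
\sigma_t(\gamma)=\gamma\exp(tB_n)
\]
defines a homomorphism, which tends to the inclusion as $t\to0$.

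By Borel's density theorem, the Lie algebra of the Zariski closure of
$\Gamma_1$ contains two distinct conjugates of $\so(n-1,1)$. That subalgebra is
maximal in $\so(n,1)$, so this closure contains $\SO_0(n,1)$. The Zariski
closure of $\sigma_t(\Gamma_0)$ therefore contains both $\SO_0(n,1)$ and
$\exp(tB_n)$. For $t\neq0$ the latter moves the line $\RR f_2$, and so does not
normalize $\so(n,1)$. Since $\so(n,1)$ is maximal in $\so(n,2)$, the group
$\sigma_t(\Gamma_0)$ is Zariski dense for every $t\neq0$.

\end{document}
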